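\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ER}{\exists\R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dec}{dec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{The Complexity of Approximating\\ Order Types and Stretchability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{partial order type} prescribes a left turn or a right turn for some triples of $n$ elements. We want to place the elements in the plane so that as many of these constraints as possible hold. Any placement in general position, or else its mirror image, satisfies half of them.

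Dorfer, Hahn, Kirn, Miltzow, and Vogtenhuber (arXiv:2612.05853) recently showed that, if collinearities may be prescribed as well, the problem is $\ER$-hard to approximate within some factor very close to $1$.

We determine the approximation threshold. For every $\eps>0$, it is $\ER$-hard to distinguish realizable partial order types from those in which no placement satisfies a fraction $1/2+\eps$ of the constraints. The same optimal bound holds for the stretchability of partially specified simple pseudoline arrangements. We also prove, unconditionally, that satisfying a fraction $1/2+\eps$ of a realizable instance can require a grid of size $2^{2^{n^{\Omega(1)}}}$.
\end{abstract}

\section{Introduction}

A \emph{partial order type} on a set $V$ is a set of constraints of the form ``$x,y,z$ make a left turn'' or ``$x,y,z$ make a right turn'', with at most one constraint on any three elements. The \emph{value} of a placement $V\to\R^2$ is the fraction of the constraints that it satisfies. The instance is \emph{realizable} if some placement has value $1$. In the dual problem, \emph{simple partial stretchability}, we look for lines whose slopes are in a given order, and a constraint prescribes the order of the three crossings in a triple of lines. For both problems, value $1/2$ is reached by taking any solution in general position and reflecting it in the $x$-axis if necessary. We ask whether one can do better on realizable instances.

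The exact problems have a long history. Knuth~\cite{knuth} showed that it is NP-complete to decide whether a partial order type extends to an abstract order type. By the work of Mn\"ev~\cite{mnev}, see also Shor~\cite{shor}, realizability is as hard as solving arbitrary systems of polynomial inequalities. Goodman, Pollack, and Sturmfels~\cite{gps} found order types all of whose integer realizations have doubly exponential coordinates.

The natural setting for these results is the class $\ER$ of problems with a polynomial-time reduction to ETR, the problem of deciding whether a system of polynomial equations and inequalities has a real solution. This class contains NP and is contained in PSPACE~\cite{canny}. Many of its complete problems in geometry were obtained by reduction from realizability or stretchability. They are surveyed in~\cite{compendium}.

For many NP-hard problems the best possible approximation factor is known, starting with the work of H\aa stad~\cite{hastad}. The corresponding theory for $\ER$ began in 2026, when Stade~\cite{stade} proved a PCP theorem for this class, with a small constant gap $\eps_0$. Dorfer, Hahn, Kirn, Miltzow, and Vogtenhuber~\cite{dorfer} transferred it to geometry. They showed that it is $\ER$-hard to distinguish value $1$ from value at most $1-\eps_0/271872$ for partial order types that may also contain collinearity constraints. They also gave approximation schemes for dense instances of both problems. Their results leave open where the approximation threshold lies, and whether partial stretchability has an $\ER$-hardness gap at all (see Table~1 in~\cite{dorfer}).

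We prove that distinguishing value $1$ from value less than $1/2+\eps$ is $\ER$-hard for both problems, without collinearity or concurrency constraints. Thus the reflection algorithm is optimal unless $\mathrm P=\ER$, and nondeterminism does not help unless $\mathrm{NP}=\ER$. The construction also gives a robust form of the theorem of Goodman, Pollack, and Sturmfels: doubly exponential coordinates can be necessary just to reach value $1/2+\eps$.

There are two obstacles. A placement of value $1/2+\eps$ need not satisfy any of the usual arithmetic gadgets completely. Moreover, all our constraints are strict inequalities, so equations can only be enforced approximately. We use a density theorem to find a large pattern whose radial orderings around many distinguished points are well behaved, and we show that such a pattern performs arithmetic with high precision. We then compose this gadget with a two-player game that forces the precision to be doubly exponential.

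Section~\ref{sec:prelim} contains definitions and the results that we quote. Section~\ref{sec:red} describes the reduction, and Section~\ref{sec:grid} derives the bound on the grid size.

\section{Order types and radial views}
\label{sec:prelim}

The orientation of three points is $\chi(p,q,r)=\sign\det(q-p,r-p)$. A satisfied constraint remains satisfied under small perturbations. When bounding the value, we may therefore assume \emph{general position}: the points are distinct and no three are collinear.

Associate the line $y=ax+b$ with the point $(a,b)$. For three lines of increasing slopes, the order of their crossings is given by the orientation of the three points. An instance of simple partial stretchability is hence a partial order type together with a linear order, along which the $x$-coordinates are required to increase.

Let $S$ be an ordered index set with $|S|\ge4$. If $g=(g_i)_{i\in S}$ has distinct entries in $\R\cup\{\infty\}$, apply the M\"obius transformation that sends the first three to $\infty,0,1$, and let $v_S(g)\in\R^{|S|-3}$ consist of the other entries. We use the same notation for longer vectors, restricting them to $S$ first. Given points $B_i$, $i\in S$, we say that a point $p$ \emph{sees} $g$ if the lines $pB_i$ have coordinates $g_i$ in some projective coordinate on the pencil of lines through $p$. The \emph{view} from $p$ is $v_S(p)=v_S(g)$. It consists of cross-ratios, and $p$ sees exactly those $g$ with $v_S(g)=v_S(p)$.

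We write $[N]=\{1,\dots,N\}$. Besides quantifier elimination over the reals, we use five known results. An instance of ETR-INV consists of constraints $x=1$, $xy=1$, and $x+y=z$ on variables in $[1/2,2]$.

\begin{fact}[{Stade~\cite[Theorem 2]{stade}}]\label{f:pcp}
For some $\eps_0>0$, it is $\ER$-hard to distinguish satisfiable instances of ETR-INV from those in which at most a fraction $1-\eps_0$ of the constraints can be satisfied.
\end{fact}

A two-player game is a \emph{projection game} if the two questions and the first player's answer determine the only accepted answer of the second player. The first repetition bound for such games that does not depend on the number of answers is due to Rao~\cite{rao}.

\begin{fact}[Dinur and Steurer~\cite{ds}]\label{f:rep}
If a finite projection game has value at most $\rho<1$, then its $k$-fold parallel repetition has value at most $(2\sqrt\rho/(1+\rho))^{k/2}$.
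\end{fact}

\begin{fact}[{special case of \cite[Theorem 1]{jpt}}]\label{f:gap}
Consider an integer polynomial of degree at most $4$ in $n$ variables, with coefficients of absolute value at most $H\ge2$. Its minimum on $[1/2,2]^n$ is zero or has absolute value at least $H^{-2^{O(n)}}$.
\end{fact}

\begin{fact}[{\L ojasiewicz inequality \cite[Section 2.6]{bcr}}]\label{f:loj}
Let $f,q$ be polynomials such that $f=0$ implies $q=0$ on a closed semialgebraic set $Z$. Then there are positive integers $C,\ell,\ell'$ with $|q(v)|^\ell\le C(1+\|v\|^2)^{\ell'}|f(v)|$ for all $v\in Z$.
\end{fact}

The last result is the multidimensional Szemer\'edi theorem, in the counting form given by Varnavides' averaging argument.

\begin{fact}[\cite{fk,varnavides}]\label{f:sz}
For every finite $Q\subset\Z^d$ and $\alpha>0$ there is $c_0>0$ with the following property. For large $L$, every subset of $[L]^d$ of density at least $\alpha$ contains $c+rQ$ for at least $c_0L^{d+1}$ pairs $(c,r)\in\Z^d\times\Z_{>0}$.
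\end{fact}

\section{$\ER$-hardness of exceeding one half}
\label{sec:red}

We first build a gadget of constant size that tests algebraic conditions on a view. We then define the game, explain how its answers are encoded by slopes, and put the pieces together.

\subsection{A gadget for radial views}

Fix a nonempty set $\Omega\subset\R^N$ of vectors with distinct entries. We think of these vectors as the permitted lists of slopes, and write $m_1,\dots,m_N$ for the coordinate functions. Let $\cR$ be the ring of functions on $\Omega$ of the form $f/q$, where $f,q\in\Q[m_1,\dots,m_N]$ and $q$ has no zero on $\Omega$. Every element without zeros is invertible in $\cR$. For $c=(x,y)\in\cR^2$, put
\[u_i(c)=y-m_ix.\]
The level sets of $u_i$ are called \emph{$i$-lines}. The vector $\n=(0,1)$ satisfies $u_i(\n)=1$ for all $i$.

\subsubsection{Separated drawings}

Let $S\subseteq[N]$ with $|S|\ge4$, and let $Q\subset\cR^2$ be finite. A \emph{separated drawing} of $Q$ consists of points $B_i$ for $i\in S$ and $P(c)$ for $c\in Q$, together in general position, such that:
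\begin{enumerate}
\item $P(Q)$ lies in an open convex set $\Delta$ that meets none of the lines $B_iB_j$.
\item For every $i\in S$, every $i$-line $\ell$, and every integer $j\ne0$, the sets $P(Q\cap\ell)$ and $P(Q\cap(\ell+j\n))$ span disjoint intervals in the radial ordering of $\Delta$ around $B_i$.
\end{enumerate}
Nothing is assumed about the order in which these intervals appear.

\begin{lemma}\label{lem:rigid}
Let $f,q$ be polynomials over $\Q$ with $f(v_S(m))=0$ and $q(v_S(m))\ne0$ for all $m\in\Omega$. There is a finite $Q\subset\cR^2$ such that every separated drawing of $Q$ has a point $p\in P(Q)$ with
\[|f(v_S(p))|<|q(v_S(p))|.\]
\end{lemma}

\begin{proof}
Assume $S=[s]$. For $i\ge3$ let $\kappa_i=(m_i-m_2)/(m_i-m_1)$, so that $v_S(m)=(\kappa_i/\kappa_3)_{i\ge4}$. Write $[x,y]$ for the unique $c$ with $u_1(c)=x$ and $u_2(c)=y$. We choose three parameters, in this order: a finite set $F\subset\cR^2$ containing $0$ and $\n$, which is specified at the end of the proof; a large integer $T$; and a much larger multiple $W$ of $4$.

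\medskip\noindent\emph{The pattern.}
For $i\ge3$, \emph{web $i$} consists of the $1$-lines, the $2$-lines, and the $i$-lines. We call them families $k=1,2,3$. Put $(n_1,n_2,n_3)=(\kappa_i,-1,1-\kappa_i)$ and give $c$ the coordinates
\[(c_1,c_2,c_3)=(n_1u_1(c),\ n_2u_2(c),\ n_3u_i(c)).\]
This identifies $\cR^2$ with the triples of sum zero, and $\n$ with $(n_1,n_2,n_3)$. For $a\in\Z^2$ let $\bar a=a_1n_1+a_2n_2$. The vectors $d_1=(1,0)$, $d_2=(0,1)$, and $d_3=(-1,-1)$ satisfy $\bar d_k=n_k$.

Let $A=-A$ be a finite subset of $\cR$ that contains the coordinates, in all webs, of all points of $tF$ for $t\in[W]$. Let $\Box=\{-W,\dots,W\}^2$. The set $Q$ consists of all points whose three coordinates in some web have the form $w+\bar a$ with $w\in A$ and $a\in\Box$. In a given web, let $\ell_k(w,a)$ be the line $c_k=w+\bar a$. A \emph{stack} is obtained by fixing $k$ and $w\in A$ and letting $a$ run through the intersection of $\Box$ with a coset of $\Z d_k$. For each $k$ and $w$ there are at most $4W+1$ stacks, each with at most $2W+1$ lines.

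\medskip\noindent\emph{Narrow lines and a large increment.}
Consider a separated drawing of $Q$. Let $L_{ij}$ be an affine function that vanishes at $B_i$ and $B_j$ and is positive on $\Delta$. For web $i$ we use the classical additive coordinates of three pencils,
\[\phi_1=\log\frac{L_{1i}}{L_{12}},\qquad \phi_2=\log\frac{L_{12}}{L_{2i}},\qquad \phi_3=\log\frac{L_{2i}}{L_{1i}}.\]
They sum to zero, and on $\Delta$ they are strictly monotone functions of the direction from $B_1$, $B_2$, and $B_i$, respectively. We abbreviate $\phi_k(P(c))$ to $\phi_k(c)$. The \emph{range} of a line $\ell$ of family $k$ is the interval spanned by $\phi_k(Q\cap\ell)$, and its \emph{width} is the length of this interval. The lines of a stack have disjoint ranges. Each of them contains two points of $Q$, so its width is positive.

Let $G_i>0$ be the largest number such that some stack of web $i$ has $T$ lines of width at least $G_i$. A line of web $i$ is \emph{narrow} if its width is at most $G_i$. Every stack has fewer than $T$ lines that are not narrow.

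Cut a stack that attains $G_i$ into nine consecutive pieces of nearly equal size. One piece has at least $T/9$ disjoint ranges of length at least $G_i$. We obtain lines $\ell_k(w,a)$ and $\ell_k(w,a+t_id_k)$, with $1\le t_i\le W/4$, whose ranges are at distance at least $(T/9-2)G_i$.

Let $F^*=\bigcup_i t_iF$. For $c\in F^*$, the line of family $k$ through $j\n+c$ is $\ell_k(c_k,jd_k)$, which stays in one stack as $j$ varies. Since $W/4>3s^2|F|T$, we can fix $j\in[W/4]$ such that, in every web, all lines through points of $j\n+F^*$ are narrow. We claim that in web $i$, for the family $k$ found above and $t=t_i$,
\begin{equation}\label{eq:signal}
|\phi_k(j\n+t\n)-\phi_k(j\n)|\ge(T/9-8)G_i.
\end{equation}
Let $k',k''$ be the other two families. At least $W^2/4$ vectors $b\in\Z^2$ satisfy $\|b\|_\infty\le W/2$ and $a+b\in\Box$. Since $W^2/4>4T(4W+1)$, for one of them the four lines
\[\ell_{k'}(0,b),\qquad \ell_{k'}(0,b-td_k),\qquad \ell_{k''}(-w,-a-b),\qquad \ell_{k''}(0,-jd_k-b)\]
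are narrow. The first two meet the third in points of $Q$ with $k$-th coordinates $w+\bar a$ and $w+\bar a+tn_k$. They meet the fourth in points of $Q$ with $k$-th coordinates $jn_k$ and $(j+t)n_k$. As $\phi_k=-\phi_{k'}-\phi_{k''}$, the increments of $\phi_k$ on these two pairs differ by at most $4G_i$. The second pair lies on the narrow lines of family $k$ through $j\n$ and $j\n+t\n$. This proves~\eqref{eq:signal}.

\medskip\noindent\emph{Approximate arithmetic.}
Let $p=P(j\n)$. Take affine functions that define the lines $pB_1$ and $pB_2$, and divide them by $L_{12}$ to obtain functions $X$ and $Y$. Let $\xi_i,\eta_i\ne0$ be their values at $B_i$, and let $g_i=\eta_i/\xi_i$. Then $p$ sees $(\infty,0,g_3,\dots,g_s)$. With $h_\xi(X)=-\xi\log(1-X/\xi)$, we have in web $i$
\[g_i\,h_{\xi_i}(X)=-\eta_i(\phi_1-\phi_1(p)),\qquad h_{\eta_i}(Y)=\eta_i(\phi_2-\phi_2(p)).\]
Let $\alpha_i(x)$ be the value of $h_{\xi_i}(X)$ at $P(j\n+[x,0])$, and let $\beta_i(y)$ be the value of $h_{\eta_i}(Y)$ at $P(j\n+[0,y])$. Put $E_i=|\eta_i|G_i$. Assume for now that all points $[x,y]$ used below lie in $F^*$. The implied constants will depend only on $f$ and $q$.

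The $i$-lines are the level sets of $y-\kappa_ix$. By narrowness, $\beta_i(y)-g_i\alpha_i(x)$ changes by $O(E_i)$ when $[x,y]$ moves along an $i$-line. Comparing $[x,\kappa_ix]$ with $[0,0]$, and then $[y'/\kappa_i,y+y']$ with $[0,y]$, gives
\begin{equation}\label{eq:add}
\beta_i(\kappa_ix)=g_i\alpha_i(x)+O(E_i),\qquad \beta_i(y+y')=\beta_i(y)+\beta_i(y')+O(E_i).
\end{equation}
In particular $\alpha_i$ is additive up to $O(E_i/|g_i|)$.

Next we compare two webs $i$ and $l$. The function $h_\xi-h_{\xi'}$ vanishes at $0$, and its derivative has the sign of $X(1/\xi-1/\xi')$. It therefore does not change sign. Hence $\beta_i(y)-\beta_l(y)$ and $\beta_i(-y)-\beta_l(-y)$ do not have opposite signs, while their sum is $O(E_i+E_l)$ by~\eqref{eq:add}. The same argument applies to $\alpha_i$ and $\alpha_l$, so
\begin{equation}\label{eq:compare}
\beta_i(y)=\beta_l(y)+O(E_i+E_l),\qquad \alpha_i(x)=\alpha_l(x)+O(E_i/|g_i|+E_l/|g_l|).
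\end{equation}
Choose $l$ with $|g_l|$ maximal. Put $E=\max_iE_i$, $\psi=\beta_l$, $\lambda_i=\kappa_i/\kappa_l$, and $\gamma_i=g_i/g_l\in[-1,1]$. By \eqref{eq:add} and~\eqref{eq:compare},
\[\psi(\lambda_iy)=g_i\alpha_i(y/\kappa_l)+O(E)=g_i\alpha_l(y/\kappa_l)+O(E)=\gamma_i\psi(y)+O(E).\]
Now apply~\eqref{eq:signal} to a web $i$ with $E_i=E$. One of $\phi_1,\phi_2$ has at least half of the increment in~\eqref{eq:signal}, and $t\n=[t,t]$. Thus for $y_0=t$ or $y_0=\kappa_it$ we have
\[|\psi(y_0)|\ge(T/18-O(1))E.\]

Scale $f$ and $q$ by a common factor so that they have integer coefficients, and homogenize them to a common degree, with the new variable indexed by $3$. Call the results $\tilde f$ and $\tilde q$. In $\cR$, the element $\tilde f(\lambda)$ is zero and $\tilde q(\lambda)$ is invertible. Let $y=y_0/\tilde q(\lambda)$. Applying the rules for $\psi$ one operation at a time, we get
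\[\psi(y_0)=\tilde q(\gamma)\psi(y)+O(E),\qquad 0=\psi(0)=\tilde f(\gamma)\psi(y)+O(E).\]
For large $T$ it follows that $|\tilde f(\gamma)|<|\tilde q(\gamma)|$. Since $v_S(p)=(\gamma_i/\gamma_3)_{i\ge4}$, this is the desired inequality.

Every point $[x,y]$ used in this computation is $t$ times a point of a finite list that depends only on $f$, $q$, and the two chosen webs. We let $F$ consist of $0$, $\n$, and these lists for all choices of the two webs.
\end{proof}

\subsubsection{From constraints to separated drawings}

We need a set of differences on which a coloring with few colors cannot tell forward from backward. Sets with small sine sums were studied by Bourgain~\cite{bourgain}. A weak bound is enough here.

\begin{lemma}\label{lem:sines}
For every $\vartheta>0$ there is a finite nonempty set $\cD$ of positive integers such that all finitely supported $a,b:\Z\to\R$ satisfy
\[\Big|\sum_{j\in\Z}\sum_{e\in\cD}a(j)\big(b(j-e)-b(j+e)\big)\Big|\le2\vartheta|\cD|\,\|a\|_2\|b\|_2.\]
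\end{lemma}

\begin{proof}
By Parseval's identity it suffices to have $|\sum_{e\in\cD}\sin e\xi|\le\vartheta|\cD|$ for all $\xi$. For large $M$, include each integer $e\in[M,M^2]$ independently with probability $M/e$. The expected size of $\cD$ is $\Theta(M\log M)$. The expected sine sum is $O(M)$, because the partial sums of $\sum_e\sin(e\xi)/e$ are uniformly bounded. By Bernstein's inequality, each of these quantities deviates from its mean by more than $M$ with probability $\exp(-\Omega(M/\log M))$. Take a union bound over $M^4$ equally spaced values of $\xi$. Since the sine sum has derivative at most $M^4$, it is then $O(M)$ everywhere.
\end{proof}

Call a set \emph{locally closed} if it has the form $\{f=0,\ q\ne0\}$ for polynomials $f,q$ over $\Q$.

\begin{lemma}\label{lem:gadget}
Let $\eps>0$. Let $\cS$ be a family of subsets of $[N]$, each of size at least $4$, such that every subset of size at least $\eps N$ contains a member of $\cS$. For $S\in\cS$, let $v_S(\Omega)\subseteq Y_S\subseteq U_S$, where $Y_S$ is locally closed and $U_S$ is open and semialgebraic.

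There is a partial order type on \emph{anchors} $B_1,\dots,B_N$ and finitely many \emph{private} elements, in which every constraint involves a private element and every private element has an assigned position in $\cR^2$, such that:
\begin{enumerate}
\item[(a)] Let $m\in\Omega$. Evaluate the assigned positions at $m$, translate them by any common vector, and put $B_i$ at $(M,Mm_i)$. For large $M$ this placement has value $1$.
\item[(b)] Every placement in general position of value at least $1/2+\eps$ has a private point $p$ with $v_S(p)\in U_S$ for some $S\in\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y_S=\{f=0,\ q\ne0\}$ and apply Fact~\ref{f:loj} to the complement of $U_S$. After replacing $f$ by $C(1+\|v\|^2)^{\ell'}f$ and $q$ by $q^\ell$, the inequality $|f(v)|<|q(v)|$ implies $v\in U_S$. Let $Q$ be the union over $S\in\cS$ of the patterns given by Lemma~\ref{lem:rigid}. For~(b) it suffices to find a separated drawing of $Q$ with respect to some $S\in\cS$.

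Choose a basis of the rational span of $Q\cup\{\n\}$ that starts with $\n$, and identify the lattice that it generates with $\Z^d$. Fix a positive integer $\nu$ with $\nu Q\subset\Z^d$. We choose, in this order, a small $\beta>0$, a small $\vartheta>0$, a set $\cD$ as in Lemma~\ref{lem:sines}, and a large $L\ge\max\cD$. Let $\cC=[L]^d\subset\cR^2$.

The private elements are a \emph{grid point} $C_c$ with position $c$ for each $c\in\cC$, and a \emph{marker} $A_{i,u}$ with position $(0,u)$ for each pair $(i,u)$ that occurs in the constraints
\[\chi(A_{i,u_i(c)-e},\,B_i,\,C_c)=\sign e\qquad(i\in[N],\ c\in\cC,\ e\in\cD\cup-\cD).\]
In the placement described in~(a), the determinant of this triple is $Me+O(1)$. This proves~(a).

A \emph{class} is the set of markers $A_{i,u}$ with $i$ fixed and $u$ in a fixed coset of $\Z$. Each class has at most $K_0L$ markers, where $K_0$ depends only on the basis. Indeed, a $\Q$-linear map $\cR\to\Q$ that fixes $1$ sends the indices $u$ of a class to numbers of size $O(L)$ with nonzero integer differences.

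Consider a placement as in~(b), rotated so that no two points have the same height. For a point $p\neq B_i$, let $\theta_i(p)\in(0,\pi)$ be the angle of the line $B_ip$, and let $\sigma_i(p)=\pm1$ record whether $p$ is above or below $B_i$. Then
\[\chi(A,B_i,C)=\sigma_i(A)\sigma_i(C)\sign(\theta_i(A)-\theta_i(C)).\]
For each class, partition $(0,\pi)$ into at most $K=\lceil2K_0/\beta\rceil$ intervals, each containing the angles $\theta_i$ of at most $\beta L$ markers of the class. A constraint is \emph{tight} if the angles of its marker and its grid point lie in the same interval of the marker's class.

Give score $1$ to satisfied constraints and score $-1$ to the others. The average score is at least $2\eps$. Fix $i$ and a column $\{c+j\n:j\in[L]\}$ of $\cC$. The corresponding $2|\cD|L$ constraints use markers of a single class. Fix distinct intervals $I,I'$ of this class. Let $a(j)=\sigma_i(C_{c+j\n})$ if this grid point has its angle in $I$. For $-L<j\le2L$, let $b(j)=\sigma_i(A_{i,u_i(c)+j})$ if this marker exists and has its angle in $I'$. All other values of $a$ and $b$ are zero. The total score of the constraints with intervals $I,I'$ is, up to sign, the sum in Lemma~\ref{lem:sines}. Its absolute value is thus at most $4\vartheta|\cD|L$.

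It follows that the constraints that are not tight contribute at most $2\vartheta K^2\le\eps/2$ to the average score. So at least a fraction $3\eps/2$ of the constraints are tight. Fix a value of $e$ for which this remains true. Then at least a fraction $\eps/2$ of the points $c\in\cC$ have a tight constraint $(i,c,e)$ for at least $\eps N$ indices $i$.

The lines $B_iB_j$ and the horizontal lines through the anchors form at most $N^4$ cells. Hence there are $S\in\cS$, a cell $\Delta$, and a set $\cC'\subseteq\cC$ of density at least $\eps/(2^{N+1}N^4)$, such that $C_c\in\Delta$ and $(i,c,e)$ is tight for all $c\in\cC'$ and $i\in S$. By Fact~\ref{f:sz}, we have $c+r\nu Q\subseteq\cC'$ for at least $c_0L^{d+1}$ pairs $(c,r)$. The constant $c_0$ does not depend on $\beta$.

Call such a pair \emph{bad} if there are $i\in S$ and $x,x'\in Q$ with $u_i(x')-u_i(x)\in\Z\setminus\{0\}$, for which the markers
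\[A_{i,u_i(c+r\nu x)-e}\qquad\text{and}\qquad A_{i,u_i(c+r\nu x')-e}\]
lie in the same interval of their class. Given $i,x,x'$ and the point $c+r\nu x$, there are at most $\beta L$ choices for the second marker, and this marker determines $r$. So there are at most $N|Q|^2\beta L^{d+1}$ bad pairs. If $\beta<c_0/(N|Q|^2)$, some pair is not bad. By tightness, $P(x)=C_{c+r\nu x}$ is then a separated drawing of $Q$.
\end{proof}

\subsection{A game with real answers}
\label{sub:game}

Let $\Phi$ be an instance of ETR-INV, let $\Lambda$ be a positive integer, and let $\delta=2^{-2^\Lambda}$. One part of the game checks the constraints of $\Phi$. The other part forces the players to use numbers smaller than $\delta$.

\paragraph{Equations.}
We first rewrite $\Phi$ so that the values in any single equation are close to known numbers. This will allow us to prescribe the order of the $x$-coordinates. Related normalizations are used by Shor~\cite{shor} to order the variables, and by Dorfer et al.~\cite{dorfer} to make them distinct.

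For each variable $x$ of $\Phi$ introduce a second symbol $\bar x$, and call both \emph{unknowns}. With each constraint associate its polynomial $x-1$, $xy-1$, or $x+y-z$, together with the \emph{range polynomial} $(2x-1)(2-x)-\bar x^2$ of each of its variables. The new system has a parameter $\zeta$, two variables $a,b$, and variables $X_x,Y_x$ for each unknown $x$. Their intended values are $X_x=a+\zeta x$ and $Y_x=b+\zeta x$.

Write each polynomial as a sum of terms $\pm xy$, $\pm x$, and $\pm1$, and replace these by
\[\pm(X_x-a)(Y_y-b),\qquad\pm(X_x-a)\zeta,\qquad\pm\zeta\cdot\zeta.\]
Also associate with the constraint the expression $(X_x-a)\zeta-\zeta(Y_x-b)$ for each of its unknowns. When multiplied out, each expression is a sum $\sum_{i=1}^\ell\pm U_iV_i$ of bounded length. Here $U_i$ is $a$, $\zeta$, or an $X$-variable, and $V_i$ is $b$, $\zeta$, or a $Y$-variable. We state that this sum vanishes by means of new variables $h_1,\dots,h_\ell$ and the \emph{product equations}
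\[h_{i+1}=h_i\pm U_iV_i\qquad(\text{indices modulo }\ell).\]
Finally, replace each occurrence of a variable in a product equation by a new variable, and add a \emph{copy equation} that equates it with the original. The parameter $\zeta$ is not copied. The equations that come from one constraint form a \emph{block}. A block has bounded size, is connected through its variables, and contains $a$. Each variable lies in at most one product equation.

\paragraph{Levels.}
Let $\ell_0=\lceil\log_2(\Lambda+2)\rceil$ and $J=2^{10\ell_0}$. The elements of $[J]$ are called \emph{levels}. A \emph{random pair} is a pair of levels $j<j'$, drawn with probability proportional to $\lceil10J/(j'-j)\rceil$. Comparisons at all scales play a similar role for ordering problems in~\cite{ghmrc}.

\paragraph{The game.}
The referee makes $k$ independent draws of each of two kinds. In the first kind, he draws a uniformly random incidence between an equation and a variable, and sends the equation to Alice and the variable to Bob. In the second, he sends a random pair to Alice and a random one of its two levels to Bob. We denote the complete questions to Alice and Bob by $w$ and $u$.

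For each of her equations, Alice gives a \emph{scale entry} $\zeta$ and four numbers that satisfy the equation with this parameter, unused numbers being zero. For each of her pairs $j<j'$, she gives \emph{level entries} $\mu,\mu'$ and a number $\rho$ with $2\mu'=\rho\mu^2$. For each of these $8k$ numbers $\xi$, she also gives a companion $\xi'$ with $\xi^2+\xi'^2=1$. Her answer is called a \emph{label}. The labels for $w$ form an algebraic set $V_w\subset[-1,1]^{16k}$, which lies on the sphere of radius $\sqrt{8k}$.

Let $s(z)$ be the least absolute value of a scale entry or level entry of the label $z$. Let $\pi_{wu}(z)\in\R^{3k}$ consist of the scale entries and the values that $z$ gives to Bob's variables and levels. Bob answers with some $y\in[-1,1]^{3k}$. The players win if
\[s(z)>0\qquad\text{and}\qquad\|\pi_{wu}(z)-y\|_\infty\le\frac{s(z)^3}{100k}.\]

A solution of $\Phi$ gives \emph{honest labels}. Choose small positive numbers $\zeta$ and $a^{(i)},b^{(i)},h^{(i)}$ for $i\in[k]$, and an integer $H\ge3$. Choose each $\bar x$ so that its range polynomial vanishes. In the $i$-th draw of the first kind, use the intended values with $a=a^{(i)}$ and $b=b^{(i)}$, and start every sum at $h_1=h^{(i)}$. Give level $j$ the value $\zeta^{H^j}$, and take all companions nonnegative. These labels have $s>0$, and their projections $\pi_{wu}$ depend only on $u$.

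\begin{lemma}\label{lem:game}
There is an absolute constant $C$, and for every $\eta>0$ there is $k$, such that the following holds for all $\Phi$, $\Lambda$, and all strategies.
\begin{enumerate}
\item[(a)] The probability of winning with a label whose level entries all exceed $\delta$ in absolute value is at most $\eta$.
\item[(b)] Suppose that at most a fraction $1-\eps_0$ of $\Phi$ is satisfiable, and that $\Lambda\ge C|\Phi|$, where $|\Phi|$ counts variables and constraints. Then the probability of winning with any other label is at most $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the strategies are deterministic. In each part we round the answers to one kind of draw, using shared random shifts. For a win of the specified type, the rounded answers will agree in all $k$ draws with probability at least $1/2$. Once the shifts and the draws of the other kind are fixed, the rounded answers are strategies for the $k$-fold repetition of a projection game. Answers that cannot be rounded as described are replaced by arbitrary legal ones, and we keep only the finitely many answers that are used. By Fact~\ref{f:rep}, it suffices to bound the value of this projection game by an absolute constant less than $1$.

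(a) Round a level value $\mu$ to $\lfloor\log_2\log_2(2/|\mu|)+\sigma\rfloor$, with $\sigma$ uniform in $[0,1)$. In a win, the two players' double logarithms differ by at most $3/(100k)$ in each draw, so the roundings agree as required. The equation $2\mu'=\rho\mu^2$ gives $2/|\mu'|\ge(2/|\mu|)^2$. Alice's two roundings are therefore strictly increasing integers in $[0,2^{\ell_0})$, and these are her legal answers.

Let $f:[J]\to\{0,\dots,2^{\ell_0}-1\}$ be a strategy of Bob for one draw. Give the pair $j<j'$ weight $1/(j'-j)$. The total weight is at least $J(\ln J-1)\ge5.9J\ell_0$. The weight of the pairs on which $f$ increases, minus the weight of those on which it decreases, is
\[\sum_{j\ne j'}\frac{\mathbf 1[f(j)<f(j')]}{j'-j}=\sum_v\ \sum_{j\in I_{v0}}\ \sum_{j'\in I_{v1}}\frac1{j'-j}.\]
Here $v$ ranges over binary strings of length less than $\ell_0$, and $I_v$ is the set of $j$ for which the $\ell_0$-bit expansion of $f(j)$ starts with $v$. By Hilbert's inequality~\cite{hlp}, the term for $v$ is at most $\pi\sqrt{|I_{v0}||I_{v1}|}\le\pi|I_v|/2$. The sum is thus at most $\pi J\ell_0/2$, and $f$ increases on at most $64\%$ of the weight. Rounding the weights changes probabilities by a factor of at most $1.1$. So $f$ fails to increase on a random pair with probability at least $1/4$, and the value of the game is at most $7/8$.

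(b) Let $\sigma,\sigma'$ be independent and uniform in $[0,1)$. For an answer with scale entry $\zeta\ne0$, let $\iota=\lfloor\log_2|\zeta|+\sigma\rfloor$ and $\omega=\delta4^\iota$, so that $\delta\zeta^2/4\le\omega\le4\delta\zeta^2$. The rounded answer consists of $\iota$ and the cells $\lfloor\xi/\omega+\sigma'\rfloor$, where $\xi$ runs through $\zeta$ and the values of the variables. In a win of the specified type we have $s(z)^3\le\delta\zeta^2$. The roundings thus disagree with probability at most $1/(10k)$ in each draw. Alice's legal answers are the roundings of solutions of her equation in $[-1,1]$ with $\zeta\ne0$.

Fix strategies for one draw, and call a block \emph{good} if all its incidences are won. By connectivity, all variables in good blocks receive from Bob the same $\iota$ and the same cell for $\zeta$ as the variable $a$. Replace all of Bob's cells by their midpoints. Every equation of a good block then holds up to $O(\delta\zeta^2)$, so every expression of the block has value $O(\delta\zeta^2)$.

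Put $x=(X_x-a)/\zeta$ and $x'=(Y_x-b)/\zeta$ for each unknown of a good block. Then $x-x'=O(\delta)$. For a variable $x$ of $\Phi$, the range polynomial gives
\[-2xx'+5x-2-\bar x\bar x'=O(\delta).\]
It follows that $x$ and $\bar x$ are bounded, and that $x$ is within $O(\delta)$ of $[1/2,2]$. Move $x$ to the nearest point of this interval. The constraints of all good blocks now hold up to $O(\delta)$. Apply Fact~\ref{f:gap} to the sum of their squared polynomials. For large $C$, it shows that these constraints have a common exact solution. Hence at least a fraction $\eps_0$ of the blocks are not good. Since blocks have bounded size, the value of the game is $1-\Omega(\eps_0)$.
\end{proof}

\subsection{Encoding labels by slopes}

Let $d=16k$ and $D=3d+1$. We encode a label $z$, as in a Reed--Solomon code, by values of the polynomial
\[m_z(\tau)=\tau^D+\sum_{i=1}^dz_i\tau^i\]
at integers $\tau\ge2$. Since $|m_z(\tau)-\tau^D|\le2\tau^d$, values at different integers are different, even for different labels.

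Fix a finite range for $\tau$, and consider anchors $B_\tau$ indexed by part of this range. A point $p$ \emph{reads $z$ with radius $r$} on these anchors if it sees a real vector $g$ with $|g_\tau-m_z(\tau)|<c_1r^2$ for all of them. Different points can read different labels on the same anchors. The next lemma limits this. Its starting point is the trilinear relation between three one-dimensional views, known from computer vision~\cite{qk}.

\begin{lemma}\label{lem:three}
There is $c_1>0$, depending only on $k$ and the range of $\tau$, with the following property. If three distinct points read labels $z_1,z_2,z_3$ with radii $r_1,r_2,r_3$ on the same $3D+1$ anchors, then $\|z_i-z_j\|\le\max(r_i,r_j)$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Suppose not. Throughout, $\{i,j,l\}=\{1,2,3\}$. Put $d_{ij}=\|z_i-z_j\|$ and $\Pi_i=d_{ij}d_{il}>r_i^2$. In the coordinate used by the $i$-th point, its pencil consists of the lines $L_i'-x_iL_i=0$, for two affine functions $L_i,L_i'$. The determinant of three such lines is a polynomial
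\[G(x_1,x_2,x_3)=ax_1x_2x_3+\sum_iq_ix_jx_l+\sum_ib_ix_i+c.\]
It is not zero, since the three points are distinct. It vanishes on the three coordinates of each anchor.

Write $m_i=m_{z_i}=\tau^D+f_i(\tau)$. Let $\rho$ be the largest absolute value of a coefficient of $G(m_1,m_2,m_3)\in\R[\tau]$. Expand this polynomial in powers of $\tau^D$. The factor of each power has degree at most $3d<D$, so all its coefficients are at most $\rho$ in absolute value. Recall that the $f_i$ have no constant term. The factors of $\tau^{3D}$, $\tau^{2D}$, and $\tau^D$ show in turn that
\[a,\qquad\sum_iq_i,\qquad\sum_ib_i,\qquad\sum_iq_iz_i\]
are $O(\rho)$.

The distance from $z_i$ to the line $z_jz_l$ is $\Pi_i$ divided by the diameter of the circumcircle of the three labels. This is $\Omega(\Pi_i)$, since they lie on a fixed sphere. As $q_i(z_i-z_j)+q_l(z_l-z_j)=O(\rho)$, we get $q_i=O(\rho/\Pi_i)$. Consequently
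\[\sum_iq_if_jf_l=q_1(f_2-f_1)(f_3-f_1)+f_1\Big((f_2+f_3)\sum_iq_i-\sum_iq_if_i\Big)=O(\rho).\]
The factor of $\tau^0$ now shows that $c$ and $\sum_ib_iz_i$ are $O(\rho)$. As before, $b_i=O(\rho/\Pi_i)$. In particular $\rho>0$. For each $\tau$ in our range,
\[\partial_iG(m_1,m_2,m_3)=am_jm_l+(q_j+q_l)m_j+q_j(m_l-m_j)+b_i=O(\rho/\Pi_i).\]

The coordinate of $B_\tau$ in the $i$-th pencil is within $c_1\Pi_i$ of $m_i(\tau)$. Expand $G$ around $(m_1,m_2,m_3)$. The first-order terms are $O(c_1\rho)$. So are the higher-order terms, because $\Pi_j\Pi_l/\Pi_i=d_{jl}^2=O(1)$. Hence $G(m_1,m_2,m_3)=O(c_1\rho)$ at $3D+1$ values of $\tau$. Its degree is at most $3D$, so interpolation gives $\rho=O(c_1\rho)$. For small $c_1$ this is a contradiction.
\end{proof}

We also need to recover labels from exact views. Let $S$ be the disjoint union of two sets $T,T'$ of integers $\tau\geq2$, each of size at least $2D+4$. For labels $z,z'$, let $m(z,z')\in\R^S$ agree with $m_z$ on $T$ and with $m_{z'}$ on $T'$.

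\begin{lemma}\label{lem:dec}
There is a rational map $\dec$ over $\Q$ such that, for all labels $z,z'$, its denominator is nonzero at $v=v_S(m(z,z'))$ and $\dec(v)=(z,z')$.
\end{lemma}

\begin{proof}
There are $\lambda\ne0$ and $y_1\ne y_2$ such that $v_\tau=\lambda(m_z(\tau)-y_2)/(m_z(\tau)-y_1)$ for the at least $2D+1$ indices $\tau\in T$ of $v$. Consider the linear system $v_\tau B(\tau)=A(\tau)$ in the coefficients of a monic polynomial $B$ of degree $D$ and a polynomial $A$ of degree at most $D$. One solution is the coprime pair $A=\lambda(m_z-y_2)$, $B=m_z-y_1$. For any solution $A',B'$, the polynomial $A'B-AB'$ has $2D+1$ roots and so vanishes. Thus the solution is unique.

The matrix $M(v)$ of the system therefore has full column rank. Solving the normal equations expresses $B$ rationally in $v$, with denominator $\det(M^{\mathsf T}M)\ne0$. The coefficients of $B$ include the entries of $z$. The same applies to $z'$.
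\end{proof}

\subsection{Reduction}
\label{sub:reduction}

Fix $0<\eps<1/4$. Put
\[t=\lceil2/\eps\rceil,\qquad n_0=\lceil8/\eps\rceil,\qquad\eta=\frac{\eps}{3t^2n_0^2}.\]
Take $k$ from Lemma~\ref{lem:game}, which determines $d$ and $D$, and then an integer $N_0>3Dn_0^4$. Fix disjoint sets $T_1,\dots,T_t$ of $N_0$ integers $\tau\ge2$ each, and take $c_1$ from Lemma~\ref{lem:three}.

For each question $w$ to Alice and each $i\in[t]$, create a \emph{table} $(w,i)$ of $N_0$ anchors indexed by $T_i$. A \emph{test} is obtained by drawing Bob's question $u$, and then drawing $t$ questions $w_1,\dots,w_t$ to Alice independently, conditioned on $u$. As in Feige's multi-prover system~\cite{feige}, we will only need two of the $t$ answers to agree. The test uses the $N=tN_0$ anchors of the tables $(w_i,i)$.

We apply Lemma~\ref{lem:gadget} to these anchors. The set $\Omega$ consists of the vectors that agree with $m_{z_i}$ on each $T_i$, where the labels $z_i\in V_{w_i}$ have $s(z_i)>0$ and equal projections $\pi_{w_iu}(z_i)$. This set is never empty, because the $t$ questions contain at most one distinct product equation in each draw.

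The family $\cS$ consists of the sets $S=T\cup T'$ with $T\subseteq T_i$, $T'\subseteq T_{i'}$, $i<i'$, and $|T|,|T'|\ge\eps N_0/2$. A set containing no member of $\cS$ has fewer than $N_0+t\eps N_0/2\le\eps N$ elements. For $S\in\cS$ define
\begin{align*}
Z_S&=\{(z,z')\in V_{w_i}\times V_{w_{i'}}:\ s(z)>0,\ \pi_{w_iu}(z)=\pi_{w_{i'}u}(z')\},\\
Y_S&=\{v_S(m(z,z')):\ (z,z')\in Z_S\},\\
U_S&=\{v_S(g):\ \|g-m(z,z')\|_\infty<c_1r(z)^2\text{ for some }(z,z')\in Z_S\},
\end{align*}
where $r(z)=s(z)^3/(1600k)$ and $g$ ranges over real vectors with distinct entries. Clearly $v_S(\Omega)\subseteq Y_S\subseteq U_S$. The set $U_S$ is semialgebraic, and it is open because $v_S$ is an open map.

By Lemma~\ref{lem:dec}, a vector $v$ lies in $Y_S$ exactly when the denominator of $\dec$ is nonzero at $v$, $\dec(v)\in Z_S$, and $v_S(m(\dec(v)))=v$. The condition $s(z)>0$ says that a product of entries is nonzero. Clearing denominators and summing the squares of the equations shows that $Y_S$ is locally closed. So Lemma~\ref{lem:gadget} provides a gadget for the test.

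For fixed $\eps$, only finitely many gadgets occur over all $\Phi$ and $\Lambda$, and they are built into the reduction. Repeat each gadget a constant number of times, so that the resulting \emph{bundles} all have the same number of constraints. There are polynomially many tests, and each has probability at least $1/M_0$, for an integer $M_0$ polynomial in $|\Phi|$ and $\Lambda$. For a test of probability $\rho$ we create $\lceil M_0\rho\rceil$ bundles. Every copy of a gadget uses the anchors of its test and has its own private elements. The union of all copies is a partial order type $\mathcal X(\Phi,\Lambda)$, computable in time polynomial in $|\Phi|$ and $\Lambda$.

\begin{lemma}\label{lem:complete}
We can compute in polynomial time a linear order on the elements of $\mathcal X(\Phi,\Lambda)$ such that, if $\Phi$ is satisfiable, there is a realization whose $x$-coordinates increase in this order.
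\end{lemma}

\begin{proof}
Take honest labels $z_w$, and put anchor $\tau$ of table $(w,i)$ at $(M,Mm_{z_w}(\tau))$. Place the private elements as in Lemma~\ref{lem:gadget}(a), translating the gadgets so that they appear one after another from left to right. For large $M$, all constraints hold and the anchors come last. Ties between $x$-coordinates can be broken in any way by a perturbation. It remains to choose the honest labels so that the weak order inside each gadget does not depend on the solution of $\Phi$.

Consider the $i$-th draw of the first kind in a test. If Bob's variable is an original variable, all $t$ equations are copy equations and involve a single value. Otherwise they involve only the values $h$, $U$, $V$, and $h\pm UV$ of one product equation. We take as \emph{parameters} the single value in the first case, and $h$ together with those of $U,V$ that are not $\zeta$ in the second. Up to $O(\zeta)$, the parameters equal distinct members of the list
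\[a^{(i)},\qquad b^{(i)},\qquad h^{(i)}+\ell\,a^{(i)}b^{(i)},\]
where $\ell$ is a bounded integer that can be read off the test. Choose the $3k$ numbers $a^{(i)},b^{(i)},h^{(i)}$ algebraically independent over $\Q$. Then the limits, as $\zeta\to0$, of all parameters of a test are algebraically independent.

The $x$-coordinates in the gadget, before translation, are semialgebraic functions over $\Q$ of the parameters, of $\zeta$, and of the values $\mu_1,\mu_2,\dots$ of the distinct levels $j_1<j_2<\cdots$ in the test. By quantifier elimination, their weak order is determined by the signs of finitely many nonzero polynomials over $\Q$ in these quantities. Only finitely many such polynomials and limits occur over all tests and all instances. Let $H$ exceed all their degrees.

Regard one of them as a polynomial in $\zeta,\mu_1,\mu_2,\dots$ whose coefficients are polynomials in the parameters. Since $\mu_i=\zeta^{H^{j_i}}$, distinct monomials become distinct powers of $\zeta$. Their exponents are ordered lexicographically, whatever the levels are. The coefficient of the lowest power is nonzero at the limits of the parameters. For a sufficiently small constant $\zeta$, its sign there is the sign of the polynomial. The order inside each gadget can thus be looked up in a finite table.
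\end{proof}

\begin{lemma}\label{lem:sound}
If $\mathcal X(\Phi,\Lambda)$ has a placement of value at least $1/2+2\eps$, then the players can win the game with probability at least $3\eta$.
\end{lemma}

\begin{proof}
Assume general position. Call a test \emph{successful} if one of its gadgets has value at least $1/2+\eps$. At least a fraction $\eps$ of the bundles contain such a gadget. Since $\lceil M_0\rho\rceil\le2M_0\rho$, a random test is successful with probability at least $\eps/2$.

For each successful test, apply Lemma~\ref{lem:gadget}(b) to one such gadget. We obtain a point $p$, a set $S=T\cup T'$ in two tables $(w_i,i)$ and $(w_{i'},i')$, and a pair $(z,z')\in Z_S$. The point $p$ reads $z$ on $T$ and $z'$ on $T'$, both with radius $r(z)$. Record these two readings at their tables. The readings recorded at one table come from distinct points.

For each table, go through its readings in order of increasing radius. Keep a reading of radius $r$ if its label is at distance more than $r$ from all labels kept so far. By Lemma~\ref{lem:three}, any three kept readings have at most $3D$ anchors in common. It follows that fewer than $n_0$ readings are kept. Indeed, the anchor sets of $n_0$ of them would have total size at least $n_0\eps N_0/2\ge4N_0$, but also at most
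\[2N_0+n_0\binom{n_0}{3}3D<3N_0.\]

Fix positions $i<i'$ that are obtained from a random test with probability at least $\eps/t^2$. On question $w$, Alice answers with a random kept label $\tilde z$ of table $(w,i)$. On question $u$, Bob draws $w'$ conditioned on $u$, picks a random kept label $\tilde z'$ of table $(w',i')$, and answers $\pi_{w'u}(\tilde z')$. If there is no kept label, the answer is arbitrary.

The triple $(u,w,w')$ is distributed like $(u,w_i,w_{i'})$ in a random test, so we can couple the two. With probability at least $\eps/(t^2n_0^2)=3\eta$, the test is successful with positions $i,i'$, and its pair $(z,z')$ satisfies
\begin{equation}\label{eq:close}
\|\tilde z-z\|\le r(z),\qquad\|\tilde z'-z'\|\le r(z).
\end{equation}
In that case $s(\tilde z)\ge s(z)/2>0$, and the projections of $\tilde z$ and $\tilde z'$ differ by at most $2r(z)\le s(\tilde z)^3/(100k)$. The players therefore win.
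\end{proof}

\begin{theorem}\label{thm:main}
For every $\eps>0$, it is $\ER$-hard to distinguish realizable partial order types from those in which every placement has value less than $1/2+\eps$. The same holds for simple partial stretchability.
\end{theorem}

\begin{proof}
Let $\Phi$ be an instance from Fact~\ref{f:pcp}, and let $\Lambda=\lceil C|\Phi|\rceil$. Construct $\mathcal X(\Phi,\Lambda)$ and the order of Lemma~\ref{lem:complete}. If $\Phi$ is satisfiable, there is a realization that respects this order. Otherwise the game has value at most $2\eta$ by Lemma~\ref{lem:game}. By Lemma~\ref{lem:sound}, every placement then has value less than $1/2+2\eps$, whether or not it respects the order. Halving $\eps$ gives both statements.
\end{proof}

Since value $1/2$ is always attainable, the constant in Theorem~\ref{thm:main} is best possible.

\section{Approximate realizations requiring doubly exponential grids}
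\label{sec:grid}

Value $1/2$ can be reached on a grid of quadratic size, by putting the $i$-th element at $(i,i^2)$ and reflecting if necessary. Theorem~\ref{thm:main} suggests that any fixed improvement needs far larger coordinates. We can prove this without a complexity assumption and without Fact~\ref{f:pcp}. Stade~\cite[Theorem 3]{stade} has a related result for ETR-INV, on the algebraic degree of assignments whose value is close to $1$.

\begin{theorem}\label{thm:grid}
For every $\eps>0$ there is $c>0$ such that the following holds for infinitely many $n$. There is a realizable partial order type on $n$ elements for which every integer placement of value at least $1/2+\eps$ has a coordinate of absolute value at least $2^{2^{n^c}}$.
\end{theorem}

\begin{proof}
Again it suffices to treat value $1/2+2\eps$. Let $\Phi$ consist of the single constraint $x=1$, and let $\Lambda$ be large. Then $\mathcal X(\Phi,\Lambda)$ is realizable and has $n=\Lambda^{O(1)}$ elements.

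Consider an integer placement of value at least $1/2+2\eps$, with coordinates bounded by $G$. Scale it by $100Gn^2$, and move the points one at a time, by at most $n^2$ in each coordinate, to integer points in general position. This preserves all nonzero orientations.

Apply the proof of Lemma~\ref{lem:sound} to the new placement. The wins described by~\eqref{eq:close} have probability greater than $\eta$. By Lemma~\ref{lem:game}(a), one of them has $s(\tilde z)\le\delta$. Its test gives a point $p$ and a pair $(z,z')$ with $0<s(z)\le2\delta$, such that $p$ sees a vector within $O(s(z)^6)$ of $m(z,z')$.

The rational map $g\mapsto\dec(v_S(g))$ is defined on the compact set of all vectors $m(z,z')$, so it is Lipschitz near this set. Hence $\dec(v_S(p))$ is within $O(s(z)^6)$ of $(z,z')$. Its entry in the position where $z$ attains $s(z)$ is thus nonzero and has absolute value at most $3\delta$. This entry is the value of one of finitely many rational functions over $\Q$ at the integer coordinates of $p$ and the anchors. It is therefore at least $(Gn)^{-O(1)}$ in absolute value. We conclude that $G\ge2^{\Omega(2^\Lambda)}$.
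\end{proof}

\section{Concluding remarks}

We showed that $1/2$ is the approximation threshold for partial order types and for simple partial stretchability, even on realizable instances. If collinearity constraints are allowed, as in~\cite{dorfer}, Theorem~\ref{thm:main} still applies. The obvious algorithm then guarantees only $1/3$, by also trying a placement on a single line, and we do not know where between $1/3$ and $1/2$ the threshold lies. Our gadgets have constant size, but the constant comes from the multidimensional Szemer\'edi theorem. A quantitative replacement for this step would be needed to let $\eps$ decrease with $n$ at a useful rate. It is also open whether the exponent $n^c$ in Theorem~\ref{thm:grid} can be improved to $\Omega(n)$.

\end{document}
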